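\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\def\SU{\mathrm{SU}}
\def\dcl{\mathrm{dcl}}
\def\acl{\mathrm{acl}}
\def\cl{\mathrm{cl}}
\def\cb{\mathrm{Cb}}
\def\tp{\mathrm{tp}}
\def\stp{\mathrm{stp}}
\def\M{\mathfrak M}
\def\Q{\overline Q}
\def\code#1{\ulcorner#1\urcorner}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\def\Notind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\mathchardef
\nn="3236\hss$#1\nn$\kern1.4\wd0\hss}\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0
\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\nind{\mathop{\mathpalette\Notind{}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
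\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\def\bew{\par\noindent{\em Proof: }}
\def\bewbeh{\par\noindent{\em Proof of Claim: }}

\begin{document}
\title{Countably categorical supersimple theories have finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{simple; supersimple; $\omega$-categorical; $\SU$-rank; internal; foreign; closure; CM-trivial; group configuration}
\subjclass[2020]{03C45, 03C35}
\begin{abstract}
Every $\omega$-categorical supersimple theory has finite $\SU$-rank. This extends the finite rank theorem of Cherlin, Harrington and Lachlan to supersimple theories, and removes the hypothesis of CM-triviality from a theorem of Evans and Wagner. The proof shows that a type of rank $\omega$ would give rise to a generically doubly transitive group action, which $\omega$-categoricity forbids.
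\end{abstract}
\maketitle

\section{Introduction}
Recall that a countable complete theory is {\em $\omega$-categorical} if it has finitely many $n$-types for every $n$, and {\em supersimple} if every finitary type has an ordinal $\SU$-rank. By work of Lachlan \cite{la74} and of Cherlin, Harrington and Lachlan \cite{chl}, an $\omega$-categorical superstable theory has finite rank and is one-based. Both conclusions rest on the theorem of Cherlin and Zilber that an $\omega$-categorical strongly minimal set is locally modular. For supersimple theories the second conclusion fails: Hrushovski has constructed an $\omega$-categorical structure of $\SU$-rank $1$ which is not one-based (see \cite[Section 6.2]{wa00}). Whether the first conclusion survives is a long-standing problem. Evans and Wagner \cite{ew} proved that it does for groups, and for theories which are CM-trivial, that is, not $2$-ample in the hierarchy studied by Palac\'\i n and Wagner \cite{pw}. More recently, Baldwin, Freitag and Mutchnik \cite{bfm} obtained finite rank for simple theories which eliminate quantifiers in a finite relational language.

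We shall solve the problem in general: {\em every $\omega$-categorical supersimple theory has finite $\SU$-rank} (Theorem \ref{main}). No bound on ampleness and no restriction on the language is needed. It follows that such a theory is analysable in types of rank $1$, and that these determine its place in the ample hierarchy.

The proof takes place in the geometry induced on a type of rank $\omega$ by closure under types of finite rank. By $\omega$-categoricity the closed sets of finite dimension are definable. If all lines are finite, also after adding parameters, the ranks of the forking extensions are bounded, which is absurd. If some line is infinite, we take a point lying on two such lines and analyse it over the plane they span. The first step of this analysis is non-orthogonal to a minimal type which also occurs on one of the lines. This allows us to define it over parameters so small that two points of the plane are still independent over them. So we obtain what would be, in a stable theory, a generically doubly transitive binding group, and we show that no such thing exists.

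The last step uses two published results: the group configuration theorem for $\omega$-categorical simple theories, due to Ben-Yaacov, Toma\v si\'c and Wagner \cite{by,btw02,btw04,tw}, and the theorem of Evans and Wagner \cite{ew} that $\omega$-categorical supersimple groups are finite-by-abelian-by-finite. The idea of combining them to bound the size of a family of correspondences comes from the treatment of pseudolinearity in \cite{tw}, and binding groups in simple theories are studied in \cite{byw}. The descent of a minimal type to a smaller base in Section 2 is a classical argument. Our use of it is inspired by the analysis of canonical bases by Chatzidakis \cite{zoe} and by Palac\'\i n and Wagner \cite{pw}, and by the role of rigid Galois groups in \cite{hpp}.

For simplicity theory we refer to \cite{wa00}. Except in Corollary \ref{simple}, the theory $T$ is $\omega$-categorical and supersimple, and we work in $\M^{eq}$ for a monster model $\M$. Since $T$ eliminates hyperimaginaries \cite{bpw}, Lascar strong types are strong types. Lower case letters denote imaginaries, and sets of parameters are contained in the algebraic closure of a finite set unless we say otherwise. Over such a set there are finitely many types in each sort, so invariant subsets of a sort are definable. By supersimplicity every algebraically closed subset of $\acl(a)$, and the algebraic closure of every canonical base of a finitary type, is the algebraic closure of a single imaginary. We shall often identify such a set with a generator. Naming finitely many parameters preserves our hypotheses on $T$.

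\section{Internality and non-orthogonality}

We begin by fixing the terminology.

\begin{definition} Let $Q$ be an $E$-invariant set of imaginaries, possibly of the size of the monster model. A type $\tp(a/E)$ is
\begin{itemize}
\item {\em almost $Q$-internal} if $a\in\acl(C\cup Q)$ for some $C\supseteq E$ with $a\ind_EC$;
\item {\em foreign} to $Q$ if $a\ind_CQ$ for all $C\supseteq E$ with $a\ind_EC$.
\end{itemize}
The {\em closure} of a set $A$ is $\cl(A)=\{c:\SU(c/A)<\omega\}$.
\end{definition}

By the Lascar inequalities $\cl$ is a closure operator. It is the $\Sigma$-closure of \cite{pw} for the family $\Sigma$ of types of finite rank. Internality in a family of types is understood as usual.

\begin{fact}[{\cite[Lemmas 2.2 and 2.3]{pw}}]\label{cbase}
Let $E\subseteq C$ with $E$ algebraically closed, and suppose $a\ind_EC$ and $a\nind_Cz$.
\begin{enumerate}
\item If $(C_i:i<\omega)$ is an $E$-indiscernible sequence in $\tp(C/E)$, the corresponding conjugates of $\tp(z/C)$ are pairwise non-orthogonal.
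\item The canonical base $u=\cb(Cz/Ea)$ lies in $\acl(Ea)\setminus E$, and $\tp(u/E)$ is internal in the family of $E$-conjugates of $\tp(z/C)$.
\end{enumerate}
\end{fact}

Call a strong type of $\SU$-rank $1$ {\em minimal}. Every non-algebraic type of finite rank is non-orthogonal to a minimal type, and non-orthogonality is an equivalence relation on minimal types \cite[Chapter 5]{wa00}. After a non-forking restriction, we may present a minimal type as $q_c=\tp(z/c)$ for a single imaginary $c$. Non-orthogonality of $q_{c'}$ and $q_{c''}$ is then an invariant, and hence definable, equivalence relation on the realizations $c',c''$ of $\tp(c)$.

\begin{definition} The {\em invariant} $\langle q_c\rangle$ of $q_c$ is the class of $c$ under this equivalence relation.\end{definition}

\begin{lemma}\label{descent} Let $E$ be algebraically closed, and suppose that $\tp(a/E)$ is non-orthogonal to a minimal type $q=q_c$. Put $B=\langle q\rangle$. Then
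\begin{enumerate}
\item $B\in E$;
\item $\tp(a/E)$ is not foreign to $\cl(B)$.
\end{enumerate}
\end{lemma}
\bew We may assume that there are $C\supseteq Ec$ and $z\models q$ with $a\ind_EC$, $z\ind_cC$ and $z\in\acl(Ca)$.

(1) Take a Morley sequence $(C_ic_i:i<\omega)$ in $\tp(Cc/E)$ starting with $Cc$. By Fact \ref{cbase}(1) the types $q_{c_0}$ and $q_{c_1}$ are non-orthogonal. So $B\in\dcl(c_0)\cap\dcl(c_1)\subseteq E$.

(2) We first show that $q$ is almost $\cl(B)$-internal. Choose $c'\equiv_Bc$ with $c'\ind_Bc$. Then $q_c$ and $q_{c'}$ are non-orthogonal, so there is a finite $D\supseteq cc'$ over which two realizations of non-forking extensions of these types are interalgebraic. Let $(z_iz'_i:i<\omega)$ be a Morley sequence over $D$ of such pairs. Each of the sequences $(z_i)$ and $(z'_i)$ is independent over $cc'$. If they were also independent of each other over $cc'$, we should have
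$$D\nind_{cc'z_{<i}z'_{<i}}z_iz'_i\qquad\text{for all }i<\omega,$$
contradicting supersimplicity. So $\bar z\nind_{cc'}\bar z'$ for some initial segments $\bar z$ and $\bar z'$.

Now $\bar z'\ind_{c'}c$, whence $c'\bar z'\ind_Bc$, while $c'\bar z'\nind_c\bar z$. Put $w=\cb(c\bar z/c'\bar z')$. By Fact \ref{cbase}(2), applied over $\acl(B)$, the type of $w$ over $B$ is internal in conjugates of $\tp(\bar z/c)$. These have finite rank, so $w\in\cl(B)$. Moreover $w\nind_Bc\bar z$ and $w\ind_Bc$, so $w\nind_c\bar z$. Hence $z_j\in\acl(cz_{<j}w)$ for some $j$. Since $z_j\ind_cz_{<j}$, the type $q$ is almost $\cl(B)$-internal.

We can therefore find $C'\ni c$ and $w'\in\cl(B)$ with $z\ind_cC'$ and $z\in\acl(C'w')$, and we may choose them with $C'w'\ind_{cz}Ca$. Then $C'\ind_cCaz$, so $a\ind_ECC'$ and $z\notin\acl(CC')$. As $z\in\acl(Ca)\cap\acl(C'w')$, we get $a\nind_{CC'}w'$.\qed

\section{Internal types and groups}

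The aim of this section is to show that a type of finite rank cannot be internal in a set without already its independent pairs depending on that set. We recall the two results on groups which we need.

\begin{definition} An {\em algebraic quadrangle} over $K$ is a tuple $(f,g,h,x,y,z)$ such that
\begin{enumerate}
\item each of $f,g,h$ is algebraic over $K$ and the other two;
\item $x$ and $y$ are interalgebraic over $Kf$, $y$ and $z$ over $Kg$, and $x$ and $z$ over $Kh$;
\item every triple other than $fgh$, $fxy$, $gyz$ and $hxz$ is independent over $K$.
\end{enumerate}
It is {\em reduced} if $f$, $g$ and $h$ are interalgebraic over $K$ with $\cb(xy/Kf)$, $\cb(yz/Kg)$ and $\cb(xz/Kh)$, respectively.
\end{definition}

\begin{fact}[Group configuration \cite{by,btw02,btw04,tw}]\label{gc}
Let $(f,g,h,x,y,z)$ be a reduced algebraic quadrangle of finite rank over $K$. Then over some extension $K'$ of $K$ by finitely many parameters there are a definable group $G$ and a definable transitive action of $G$ on a set $X$, with
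$$\SU(G)=\SU(f/K)\quad\text{and}\quad\SU(X)=\SU(x/K),$$
and there are independent generic elements $\gamma\in G$ and $\xi\in X$ such that $\gamma$ is interalgebraic over $K'$ with $\cb(\xi,\gamma\xi/K'\gamma)$.
\end{fact}

The group is constructed in \cite{by,btw04} from the germs of the generic action associated with $(f,x,y)$, and the action is recovered in \cite{tw}. The last clause expresses that a germ is the canonical base of its graph. In a general simple theory $G$ and $X$ are only almost hyperdefinable, but in the $\omega$-categorical case they are interpretable.

\begin{fact}[\cite{ew}]\label{faf}
A group $G$ definable in an $\omega$-categorical supersimple theory is finite-by-abelian-by-finite.
\end{fact}

Thus the elements of $G$ with finitely many conjugates form a normal subgroup $G_0$ of finite index, definable over the same parameters as $G$. Its conjugacy classes have bounded size, so its derived subgroup $G_0'$ is finite by B.~H.~Neumann's theorem.

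\begin{lemma}\label{bound}
In a reduced algebraic quadrangle of finite rank, $\SU(f/K)\le\SU(x/K)$.
\end{lemma}
\bew Take $K'$, $G$, $X$, $\gamma$ and $\xi$ as in Fact \ref{gc}. Let $S$ be the stabilizer of $\xi$ in $G_0$, and put $H=G_0'S$. Then $H$ is normal in $G_0$, so it depends only on the $G_0$-orbit of $\xi$. There are finitely many such orbits, so $H$ is definable over $\acl(K')$. As $H$ is commensurable with the stabilizer of $\xi$ in $G$, we have $\SU(G/H)=\SU(X)$.

The set $H\xi=G_0'\xi$ is finite, and $\gamma\xi\in\gamma H\xi$. So $\gamma\xi$ is algebraic over $K'$, $\xi$ and the coset $\gamma H$. Since $\xi\ind_{K'}\gamma$, the pair $(\xi,\gamma\xi)$ is independent of $\gamma$ over $K'$ and $\gamma H$. Hence $\gamma$, being interalgebraic with the canonical base, is algebraic over $K'$ and $\gamma H$. Therefore $\SU(G)\le\SU(G/H)=\SU(X)$.\qed

The next lemma is well known.

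\begin{lemma}\label{kappa}
Let $\Q$ be an algebraically closed $E$-invariant set containing $E$. For a finite tuple $v$ put $\kappa(v)=\acl(Ev)\cap\Q$. Then $v\ind_{\kappa(v)}\Q$.
\end{lemma}
\bew Choose $c_0\in\Q$ with $v\ind_{Ec_0}\Q$, and put $c=\cb(v/Ec_0)\in\Q$. Any conjugate $c'$ of $c$ over $Ev$ lies in $\Q$, so $v\ind_{c}c'$ and $v\ind_{c'}c$. As both are canonical bases, $c'\in\acl(c)$. Thus $c$ has boundedly many conjugates over $Ev$, and $c\in\kappa(v)$.\qed

\begin{theorem}\label{pairs}
Let $E$ be algebraically closed, $Q$ an $E$-invariant set, and $\SU(y/E)<\omega$. Suppose that
$$y_1y_2\ind_EQ$$
for all $E$-independent realizations $y_1,y_2$ of $\tp(y/E)$. Then $\tp(y/E)$ is foreign to $Q$.
\end{theorem}
\bew Suppose not, and put $\Q=\acl(E\cup Q)$. By Fact \ref{cbase}(2) there is $u\in\acl(Ey)\setminus E$ with $u\in\acl(D\cup Q)$ for some $D\supseteq E$ with $u\ind_ED$. Put $m=\SU(u/E)$, so $0<m<\omega$. Two $E$-independent realizations of $\tp(u/E)$ can be extended to two $E$-independent realizations of $\tp(uy/E)$, and so they have rank $2m$ over $\Q$. In particular $u\ind_E\Q$. We shall construct a reduced algebraic quadrangle which contradicts Lemma \ref{bound}.

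Let $I=(u_i:i<\omega)$ be a Morley sequence in $\stp(u/D)$. It is a Morley sequence over $E$, and is contained in $\acl(D\cup\Q)$. By supersimplicity there is $n\ge2$ with $D\ind_{\Q u_0\ldots u_{n-1}}I$, whence $I\subseteq\acl(\Q u_0\ldots u_{n-1})$. By indiscernibility the rank over $\Q$ of a finite subset of $I$ depends only on its size. So for every $n$-element subset $s$ of $I$ we have $I\subseteq\acl(\Q s)$, and
$$N:=\SU(s/\Q)\ge2m.$$

Let $s_1,s_2,s_3,s_4$ be consecutive blocks of $n$ elements of $I$. We may assume that $u$ is the first element of $s_4$. With the notation of Lemma \ref{kappa}, put
$$K=\acl(\kappa(s_1),\kappa(s_2),\kappa(s_3))\subseteq\Q.$$
Then $s_1,\ldots,s_4$ are independent over $K$, and $s_4\ind_EKs_1s_2s_3$. From now on $i,j,k$ denote distinct elements of $\{1,2,3\}$. We have $s_i\ind_K\Q$, so $\SU(s_i/K)=N$, and
\begin{equation}\label{eqn}
\SU(c/Ks_ic')=\SU(c/Kc')\qquad\text{for all }c,c'\in\Q.
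\end{equation}
Put
$$f_{ij}=f_{ji}=\kappa(s_is_j)\quad\text{and}\quad x_i=\kappa(s_iu).$$
Since $s_j\in\acl(\Q s_i)$, Lemma \ref{kappa} shows that $f_{ij}$ is interalgebraic with $s_j$ over $Ks_i$. Likewise $x_i$ is interalgebraic with $u$ over $Ks_i$. So by (\ref{eqn}),
$$\SU(f_{ij}/K)=N\quad\text{and}\quad\SU(x_i/K)=m.$$

\begin{claim} $(f_{12},f_{23},f_{13},x_1,x_2,x_3)$ is an algebraic quadrangle over $K$.\end{claim}
\bewbeh We have $f_{jk}\subseteq\acl(Ks_js_k)\subseteq\acl(Ks_if_{ij}f_{ik})$, so $f_{jk}$ is algebraic over $Kf_{ij}f_{ik}$ by (\ref{eqn}). Similarly $x_j\subseteq\acl(Ks_ju)\subseteq\acl(Ks_if_{ij}x_i)$, so $x_j$ is algebraic over $Kf_{ij}x_i$. This gives conditions (1) and (2).

For any $l\in\{1,2,3\}$ the triple $(f_{ij},f_{ik},x_l)$ is interalgebraic over $Ks_i$ with $(s_j,s_k,u)$. So it has rank $2N+m$, and is independent over $K$. Next, $s_k\ind_{Ku}s_is_j$ gives $x_k\ind_{Ku}s_is_j$, and $u\ind_E\Q$ gives $x_k\ind_Ku$. Hence
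$$x_k\ind_Ks_is_ju.$$
It follows that the triples $(f_{ij},x_i,x_k)$ and $(x_1,x_2,x_3)$ are independent over $K$. These are all the triples in condition (3).\qed

\begin{claim} This quadrangle is reduced.\end{claim}
\bewbeh Put $c=\cb(x_ix_j/Kf_{ij})$. Then $c\in\acl(Kf_{ij})$, and $x_j$ is algebraic over $Kcx_i$. Write
$$\bar x_i=(\kappa(s_iv):v\in s_4),$$
and define $\bar x_j$ in the same way. All elements of $s_4$ have the same type as $u$ over $\acl(Es_1s_2s_3)$, a set which contains $K$ and $c$. So $\bar x_j$ is algebraic over $Kc\bar x_i$, and $\bar x_j$ is interalgebraic with $s_4$ over $Ks_j$. Therefore
$$\SU(s_js_4/K\bar x_j)=\SU(s_j/K\bar x_j)=N=\SU(s_4/\Q)\le\SU(s_4/K\bar x_j),$$
whence
$$s_j\in\acl(Ks_4\bar x_j)\subseteq\acl(Ks_4c\bar x_i)\subseteq\acl(Ks_4cs_i).$$
As $s_4\ind_Ks_is_j$ and $c\in\acl(Ks_is_j)$, we obtain $s_j\in\acl(Ks_ic)$. So $f_{ij}$ is algebraic over $Ks_ic$, and then over $Kc$ by (\ref{eqn}).\qed

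Lemma \ref{bound} now yields $2m\le N\le m$, a contradiction.\qed

\begin{remark} If $T$ is stable and $\tp(u/E)$ is $Q$-internal, the hypothesis on pairs says that the binding group acts generically doubly transitively. Pairs cannot be replaced by single elements, as is shown by an affine space over an infinite-dimensional vector space $Q$ over a finite field.\end{remark}

\section{Closure, points and lines}

Throughout this section $p$ is a complete type over $\emptyset$ of $\SU$-rank $\omega$, and $P$ is its set of realizations. The results will be used in the next section to show that no such type exists.

If $a\in P$ and $A$ is any set, then either $a\ind A$ or $a\in\cl(A)$. By symmetry of forking, $\cl$ induces a pregeometry on $P$.

\begin{lemma}\label{basis}
Let $a_1,\ldots,a_k\in P$ with $a_i\notin\cl(Ba_{<i})$ for all $i$. Then $a_1\ldots a_k\ind_B\cl(B)$.
\end{lemma}
\bew If $c\in\cl(B)$ then $a_i\notin\cl(Bca_{<i})$, so $a_i\ind Bca_{<i}$ for all $i$. The result follows by transitivity.\qed

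For finite $A$ the set $P\cap\cl(A)$ is $A$-invariant, and hence definable. We write $\code A$ for its canonical parameter.

\begin{lemma}\label{flat}
Let $A\subseteq P$ be finite. Then $\cl(\code A)=\cl(A)$, and $\code A\in\dcl(A')$ for every $A'$ with $\cl(A')=\cl(A)$.
\end{lemma}
\bew The second assertion is clear, and gives $\cl(\code A)\subseteq\cl(A)$. Given $a\in A$, choose $a'\equiv_{\code A}a$ independent of $A$ over $\code A$. Then $a'\in P\cap\cl(A)$, so $\SU(a/\code A)=\SU(a'/A)<\omega$.\qed

\begin{definition} A {\em point over $B$} is an equivalence class of $P\setminus\cl(B)$ under the relation $\cl(Ba)=\cl(Ba')$. A {\em point} is a point over $\emptyset$.\end{definition}

The following proposition is the main step.

\begin{proposition}\label{lines}
For all $a,b\in P$, the set $\cl(ab)$ contains only finitely many points.
\end{proposition}
\bew Suppose not. For $a\in P$ the imaginary $\code a$ lies in $\dcl(a)$ and has the same closure as $a$, so it has rank $\omega$. Replacing $p$ by its type, we may assume that points are singletons. Then any two distinct elements of $P$ are independent. If they lie in $\cl(ab)$, their closure is $\cl(ab)$, and so $\ell=\code{ab}$ is definable over them.

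As $P\cap\cl(\ell)$ is infinite, it contains some $y\notin\acl(\ell)$. Let $y_0\ne y$ be another of its elements, and choose
$$\ell'y'_0\equiv_y\ell y_0\quad\text{with}\quad\ell'y'_0\ind_y\ell y_0.$$
Then $y'_0\notin\cl(\ell)$ and $y_0\notin\cl(\ell')$. So $y$ is the only element of $P\cap\cl(\ell)\cap\cl(\ell')$, and $y\in\dcl(\ell\ell')$. Put $\pi=\code{yy_0y'_0}$. By Lemma \ref{flat} we have $\pi\in\dcl(\ell y'_0)$, and by Lemma \ref{basis} we have $y'_0\ind_\ell\cl(\ell)$. Together with the same argument for $\ell'$, this gives
\begin{equation}\label{markov}
y\ind_\ell\pi\quad\text{and}\quad y\ind_{\ell'}\pi.
\end{equation}
In particular $y$ is algebraic neither over $\pi\ell$ nor over $\pi\ell'$. Put
$$E=\acl(\pi y)\cap\acl(\pi\ell)\cap\acl(\pi\ell').$$
As $\pi\in E$ and $y\in\cl(\pi)$, the type $\tp(y/E)$ has finite rank. It is not algebraic, so it is non-orthogonal to a minimal type $q$. Put $B=\langle q\rangle$. By Lemma \ref{descent},
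\begin{equation}\label{nonforeign}
B\in E,\quad\text{and}\quad\tp(y/E)\text{ is not foreign to }\cl(B).
\end{equation}

\begin{claim} $B\in\acl(\ell)$ or $B\in\acl(\ell')$.\end{claim}
\bewbeh By Fact \ref{cbase}(2) there is $u\in\acl(Ey)\setminus E$ whose type over $E$ is internal in the family of $E$-conjugates of $q$. All these conjugates have invariant $B$, since $B\in E$. As $u\in\acl(\pi y)$, the definition of $E$ shows that $u\notin\acl(\pi\ell)$ or $u\notin\acl(\pi\ell')$.

Suppose the former, and put $F=\acl(\pi\ell)\supseteq E$. Then $\tp(u/F)$ is non-algebraic and internal in the same family, so it is non-orthogonal to some $E$-conjugate $q'$ of $q$. Since $u\in\acl(Fy)$, so is $\tp(y/F)$. By (\ref{markov}) this type does not fork over $\ell$, so $\stp(y/\ell)$ is non-orthogonal to $q'$. Hence $B=\langle q'\rangle\in\acl(\ell)$ by Lemma \ref{descent}(1). The other case is the same.\qed

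By symmetry we may assume that $B\in\acl(\ell)$. Let $y_1,y_2$ be any two $E$-independent realizations of $\tp(y/E)$.

\begin{claim} $y_2\notin\cl(By_1)$.\end{claim}
\bewbeh Suppose otherwise. Conjugating over $E$ we may assume $y_1=y$, and conjugating $y_2$ over $Ey$ we may assume $y_2\ind_Ey\ell$. Now $y_2\in\cl(By)\subseteq\cl(\ell)$. Choose $y_3\equiv_{E\ell}y_2$ with $y_3\ind_{E\ell}y_2$. As $y_2\notin\acl(E\ell)$, the elements $y_2$ and $y_3$ of $P\cap\cl(\ell)$ are distinct, so $\ell\in\dcl(y_2y_3)$. But $y_2y_3\ind_E\ell$, whence $\ell\in E\subseteq\acl(\pi\ell')$. Therefore $y\in\dcl(\ell\ell')\subseteq\acl(\pi\ell')$, a contradiction.\qed

Since $y_1\equiv_Ey_2$, we also have $y_1\notin\cl(B)$. The elements $B$, $y_1$ and $y_2$ all lie in $\cl(\pi)$. By adding some of $y,y_0,y'_0$ if necessary, we can therefore extend $y_1y_2$ to a tuple $\bar y$ in $P$ which satisfies the hypothesis of Lemma \ref{basis} over $B$, and for which $\cl(B\bar y)=\cl(\pi)$. Then $\pi\in\dcl(B\bar y)$ by Lemma \ref{flat}, so
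$$E\subseteq\acl(\pi y_1)\subseteq\acl(B\bar y).$$
Lemma \ref{basis} gives $Ey_1y_2\ind_B\cl(B)$, and as $B\in E$ we get
$$y_1y_2\ind_E\cl(B).$$
By Theorem \ref{pairs} the type $\tp(y/E)$ is foreign to $\cl(B)$. This contradicts (\ref{nonforeign}).\qed

\begin{corollary}\label{locfin}
For every finite set $B$ and all $a_1,\ldots,a_k\in P$, the set $\cl(Ba_1\ldots a_k)$ contains only finitely many points over $B$.
\end{corollary}
\bew Suppose first that $k\le2$. If there were infinitely many points over $B$, then infinitely many of them would contain a realization of one and the same $p'\in S(B)$, which has rank $\omega$. By exchange, two of these realizations generate $\cl(Ba_1\ldots a_k)$ over $B$. This contradicts Proposition \ref{lines} for $p'$ in the theory $T(B)$.

We continue by induction on $k$, for all $B$ simultaneously. The set $\cl(Ba_1\ldots a_k)$ contains finitely many points over $Ba_1$, with representatives $b_1,\ldots,b_r$ say. Every element of $P\cap\cl(Ba_1\ldots a_k)$ lies in $\cl(Ba_1)$ or in one of the sets $\cl(Ba_1b_j)$, and each of these contains only finitely many points over $B$.\qed

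\section{Finiteness of the rank}

We can now prove the main result.

\begin{theorem}\label{main}
In an $\omega$-categorical supersimple theory every finitary type has finite $\SU$-rank.
\end{theorem}
\bew Otherwise there is a type of rank exactly $\omega$. By supersimplicity it has a restriction $p$ of the same rank to a finite set, which we name. Let $P$ be the set of realizations of $p$. By Lemma \ref{flat} the rank
$$r=\SU(a/\code a)$$
is finite, and it does not depend on $a\in P$.

Since $\SU(p)=\omega$, there are $a\in P$ and a finite set $C$ with $r<\SU(a/C)<\omega$. Let $(a_i:i<\omega)$ be a Morley sequence in $\stp(a/C)$. Every $a_i$ forks with $C$, so by supersimplicity the sequence is not independent over $\emptyset$. Hence $a_k\in\cl(a_{<k})$ for some $k$. By Corollary \ref{locfin} the set $\cl(a_{<k})$ contains only finitely many points, so $\code{a_k}\in\acl(a_{<k})$. Therefore
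$$r<\SU(a_k/Ca_{<k})\le\SU(a_k/a_{<k})\le\SU(a_k/\code{a_k})=r,$$
a contradiction.\qed

As there are finitely many types in each sort, the rank of every definable set is finite as well. The theorem also has a local version.

\begin{corollary}\label{simple}
Let $T$ be $\omega$-categorical and simple, and $p$ a finitary type over a finite set. If $\SU(p)<\infty$, then $\SU(p)<\omega$.
\end{corollary}
\bew Name the parameters of $p$, and let $\mathfrak P$ be the definable set of realizations of $p$ with its induced structure. This structure is $\omega$-categorical and simple, and forking between its subsets is the same as in $\M$. So its ranks are at most those computed in $\M$, and it is supersimple.

Conversely, let $A$ be a small subset of $\mathfrak P$, and let $a\in\mathfrak P$ fork over $A$ with a small set $C\supseteq A$. Take a sequence $I$ such that $I$ followed by $a$ is an infinite Morley sequence over $C$. Then $I\subseteq\mathfrak P$, and $a\ind_{AI}C$. So $a\nind_AI$ and $\SU(a/AI)=\SU(a/C)$. By induction the ranks in $\mathfrak P$ and in $\M$ coincide, and Theorem \ref{main} applies.\qed

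Finally, the results of \cite{pw} now take a simple form.

\begin{corollary}
Let $T$ be $\omega$-categorical and supersimple.
\begin{enumerate}
\item Every finitary type is analysable in finitely many steps in types of $\SU$-rank $1$. In particular every regular type is non-orthogonal to a type of $\SU$-rank $1$.
\item For $n\ge1$, the theory $T$ is $n$-ample if and only if some type of $\SU$-rank $1$ is.
\end{enumerate}
\end{corollary}
\bew By Theorem \ref{main} every non-algebraic type $\tp(a/E)$ over an algebraically closed set is non-orthogonal to a minimal type. So by Fact \ref{cbase}(2) some $u\in\acl(Ea)\setminus E$ is internal in minimal types, and (1) follows by induction on the rank. Non-$n$-ampleness is preserved under unions of families and under analysability \cite[Corollary 4.16, Remark 4.18 and Theorem 4.20]{pw}, which gives (2).\qed

\begin{remark} Palac\'\i n and Wagner ask whether every type in a supersimple theory is non-orthogonal to a flat type \cite[Section 3]{pw}. As types of rank $1$ are flat, the answer is positive for non-algebraic types in the $\omega$-categorical case.\end{remark}

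\section{Final Remarks}

We have used $\omega$-categoricity in two different ways. It makes closed sets and non-orthogonality classes definable, and it forces definable groups to be almost abelian. The first use does not suffice by itself. In an infinite-dimensional vector space over an algebraically closed field, taken as a two-sorted structure, the generic type of the projective space has rank $\omega$, and its closed sets of finite dimension are definable. The argument of Proposition \ref{lines} then produces the action of $\mathrm{PGL}_3$ on a projective plane, and there is no contradiction.

Evans and Wagner prove more in the CM-trivial case, namely that every finitely based regular type in an $\omega$-categorical simple CM-trivial theory is non-orthogonal to a type of rank $1$. Our argument needs the closed sets of finite dimension to have finite rank, and so does not settle the following.

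\begin{question} Is every finitely based regular type in an $\omega$-categorical simple theory non-orthogonal to a type of $\SU$-rank $1$?\end{question}

Theorem \ref{pairs} uses only that definable groups are almost abelian. By \cite{ew} their definable subgroups are moreover commensurable with subgroups defined over the algebraic closure of the parameters of the group. In theories of finite Morley rank, this kind of rigidity for Galois groups implies the Canonical Base Property \cite{hpp}.

\begin{question} Does every $\omega$-categorical supersimple theory have the Canonical Base Property?\end{question}

\end{document}
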